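\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{rem}{Remark}

\title{On Furstenberg's transversality problem for hyperbolic toral automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two maps of $\T^d$ are transverse in Furstenberg's sense if their closed invariant sets $X,Y$ always satisfy $\dim(X\cap Y)\le\max\{0,\dim X+\dim Y-d\}$. We prove that two hyperbolic automorphisms of $\T^2$ are transverse if and only if their leading eigenvalues are multiplicatively independent. In every dimension, we prove transversality for automorphisms with real eigenvalues whose characteristic polynomials have the largest possible joint Galois group. The bound holds for any number of maps and all translates of the sets. We also show that the dimension of a closed invariant set of such a map is determined by its entropy. The main tool is an $L^q$ norm flattening theorem for non-conformal dilations.
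\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background on intersections of invariant sets}

Furstenberg \cite{Fur70} proposed to express the independence of two dynamical systems on one space by asking their invariant sets to intersect like subspaces in general position. On the torus $\T^d=\R^d/\Z^d$, the notion is as follows. We write $t^+=\max\{t,0\}$.

\begin{dfn}
Two maps $A_1,A_2$ of $\T^d$ are \emph{transverse} if
\[
\dim_H(X_1\cap X_2)\le(\dim_HX_1+\dim_HX_2-d)^+
\]
for all non-empty closed sets $X_1,X_2$ invariant under $A_1,A_2$ respectively.
\end{dfn}

His conjecture for the circle was proved independently by Shmerkin and Wu. Austin \cite{Aus22} later found a shorter proof.

\begin{thm}[\cite{Shm19,Wu19}]\label{thm:SW}
If $p,q\ge2$ are multiplicatively independent integers, then $x\mapsto px$ and $x\mapsto qx$ are transverse on $\T$.
\end{thm}

Corso and Shmerkin \cite{CS24} extended Shmerkin's method to dynamically driven self-similar measures in $\R^d$, and so treated more than two bases. Shmerkin and Usuki \cite{SU26} obtained the intersection bound for non-homogeneous self-similar sets under a Diophantine condition. All of these results concern similarities. For non-conformal sets, Algom \cite{Alg20} and Algom and Wu \cite{AW23} bounded the slices of Bedford--McMullen carpets by lines, with bounds involving the star dimension of the carpet.

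\subsection{Toral automorphisms and the main problem}

The invertible counterparts of the maps in Theorem \ref{thm:SW} are the hyperbolic automorphisms $A\in\GL_d(\Z)$. For these, invariance will mean $AX=X$. Sets invariant under several commuting automorphisms were studied by Berend \cite{Ber83}. Points whose orbit is dense for one map and not for another were studied in \cite{BET15,LM18}. We consider Furstenberg's question in this setting.

\begin{prob}\label{prob}
Which pairs of hyperbolic automorphisms of $\T^d$ are transverse?
\end{prob}

We know of no earlier transversality theorem for toral automorphisms. When $d\ge3$, the invariant sets are typically self-affine in nature, with overlapping projections to the weak directions. Thus even the terms $\dim_HX_i$ have to be determined.

Call $A\in\GL_d(\Z)$, $d\ge2$, \emph{admissible} if its characteristic polynomial is irreducible over $\Q$ and its roots are real with distinct absolute values. Every admissible matrix is hyperbolic, and for $d=2$ the converse holds. Let $0<\chi_1<\dots<\chi_{d^+}$ be the positive Lyapunov exponents of $A$. Put $S_0=0$, $S_i=\chi_1+\dots+\chi_i$ and
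\[
\Delta_A(h)=\sum_{i=1}^{d^+}\min\Big\{1,\frac{(h-S_{i-1})^+}{\chi_i}\Big\}.
\]

\begin{thm}\label{thm:dim}
Let $A$ be admissible, and let $X\subset\T^d$ be a non-empty closed invariant set of topological entropy $h$. Then
\[
\dim_HX=\dim_BX=\Delta_A(h)+\Delta_{A^{-1}}(h).
\]
\end{thm}

For $d=2$ this is the classical formula $2h/\chi_1$. In higher dimensions, the closest results known to us are Rapaport's theorems on diagonal self-affine sets and measures \cite{Rap23,Rap26}. We will need, and prove, a bound for \emph{every} strong unstable slice.

\subsection{The main theorem}

Call $A_1,\dots,A_k\in\GL_d(\Z)$ \emph{Galois independent} if the product of their characteristic polynomials has distinct roots, and its Galois group consists of all $(d!)^k$ permutations preserving the roots of each factor.

\begin{thm}[The main theorem]\label{thm:main}
Let $d,k\ge2$, and let $A_1,\dots,A_k\in\GL_d(\Z)$ be Galois independent with real eigenvalues. Let $X_c$ be a non-empty closed $A_c$-invariant set. Then, for all $z_1,\dots,z_k\in\T^d$,
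\[
\overline{\dim}_B\bigcap_{c=1}^k(X_c+z_c)\le\Big(\sum_{c=1}^k\dim_HX_c-d(k-1)\Big)^+.
\]
In particular, any two of the maps are transverse.
\end{thm}

For example, the companion matrices of $x^3-4x-1$ and $x^3-5x-1$ are transverse on $\T^3$. Indeed, these cubics are irreducible with discriminants $229$ and $473$. On $\T^2$, we obtain a complete answer to Problem \ref{prob}.

\begin{cor}\label{cor:plane}
Two hyperbolic automorphisms of $\T^2$ are transverse if and only if their leading eigenvalues are multiplicatively independent.
\end{cor}

\begin{cor}\label{cor:orbits}
Let $A_1,A_2,X_1,X_2$ be as in Theorem \ref{thm:main}.
\begin{enumerate}
\item[(i)] $\dim_H(X_1+X_2)=\min\{d,\dim_HX_1+\dim_HX_2\}$.
\item[(ii)] For all $x\in\T^d$ outside a set of packing dimension zero,
\[
\dim_H\overline{\{A_1^nx:n\in\Z\}}+\dim_H\overline{\{A_2^nx:n\in\Z\}}\ge d.
\]
\end{enumerate}
\end{cor}

\begin{rem}
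For $d=2$, the coding below leads to self-similar measures, which are within the framework of \cite{Shm19,CS24}. The non-conformal theory is needed from $d=3$ on. In those dimensions we do not classify all transverse pairs: complex eigenvalues and smaller Galois groups, including commuting pairs, are not treated.
\end{rem}

\subsection{About the proof: non-conformal $L^q$ norm flattening}\label{sec:systems}

A \emph{dilation space} is a finite-dimensional Euclidean space $G$ with a group $a_t=e^{tM}$, where $M$ is symmetric and positive definite. The eigenvalues of $M$ are its \emph{rates}. For an invariant subspace $V$, put $\tr V=\tr(M|_V)$ and regard $G/V\cong V^\perp$ as a dilation space. Let $B$ be the closed unit ball. Fix $q\ge2$, let $1/q+1/q'=1$, and for a finite measure $\mu$ put
\[
\|\mu\|=\Big(\int_G\mu(x+B)^q\,dx\Big)^{1/q}.
\]
If $G=0$, this is the total mass.

A \emph{factor} $(T,D)$ consists of a period $T>0$ and a finite non-empty family $D$ of vectors of $G$, with repetitions allowed. A \emph{system} is a finite family of factors $(T_f,D_f)$. Put
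\[
h_f=\frac{\log|D_f|}{T_f},\qquad H=\sum_fh_f,\qquad \Omega=\prod_f\R/T_f\Z.
\]
For a phase $s\in\Omega$ and a bounded interval $J$, let $\nu_sJ$ be the convolution of the counting measures
\[
\sum_{v\in D_f}\delta_{a_tv}
\]
over all $f$ and all $t\in(s_f+T_f\Z)\cap J$. Thus $\nu_sJ$ has one unit of mass for each choice of digits. Put
\[
Z(n)=\sup_{s}\|\nu_s[0,n)\|,\qquad \rho=\rho(G)=\lim_{n\to\infty}\frac1n\log Z(n).
\]
The limit exists by \eqref{eq:submult} below. Projecting the digits gives a system on $G/V$, with exponent $\rho(G/V)$. For $G\ne0$, put
\[
\rho'=\sup\Big\{\rho(G/V)-\frac{\tr V}{q'}:\ V\text{ an invariant line}\Big\}.
\]
Following Corso and Shmerkin \cite{CS24}, we call the system \emph{unsaturated} if $\rho>\rho'$.

\begin{thm}[The flattening theorem]\label{thm:flat}
Suppose that the system is unsaturated. For every $\delta>0$ there is $\eps>0$ with the following property. If $m$ is large, $s\in\Omega$, and $S$ is a $1$-separated subset of $a_mQ$ for a unit cube $Q$, then
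\[
\Big\|\sum_{x\in S}\delta_x*\nu_s[0,m)\Big\|\le |S|\,e^{(\rho-\eps)m}+e^{(\rho+2\delta)m}.
\]
\end{thm}

Passing from flattening to intersection bounds by exponential separation is Shmerkin's strategy \cite{Shm19}, which builds on Hochman \cite{Hoc14}. The induction over quotients by lines follows \cite{CS24}.

To apply this to automorphisms, we work between scales $e^{-n}$ and $e^{-(1+\eta)n}$. For each of the maps $A_c^{\pm1}$, the set $X_c$ branches non-trivially in only one expanding direction. The digits responsible for this branching are constrained by the slower coordinates, which were fixed at coarser scales. We record these constraints as extra coordinates of $G$, with rates smaller than $1$. The intersection problem then becomes a count of the mass of a single ball in $G$.

\subsection{About the proof: the local smoothing lemma}

Our proof of Theorem \ref{thm:flat} does not use the Balog--Szemer\'edi--Gowers theorem. We split $S$ into binary trees, and replace each tree by a high convolution power. Every branching level then produces a long random sum, to which the next lemma applies. Write $r_-$ and $r_+$ for the smallest and largest rates.

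\begin{lem}[The local smoothing lemma]\label{lem:local}
Suppose that the system is unsaturated. There are $c>0$ and an integer $L\ge1$ such that, for every large $\ell$, there is an integer $K$ with the following property. Let $v_1,\dots,v_{2K}\in G$ satisfy $1/2\le|v_i|\le e^{2r_+\ell}$. Let $\beta$ be the law of $\sum_i\omega_iv_i$, where the $\omega_i$ are independent and uniform on $\{0,1\}$. Then $\beta$ is supported in $a_{L\ell}B$, and
\[
\|\beta*\nu_s[0,L\ell)\|\le e^{(\rho L-c)\ell}\qquad(s\in\Omega).
\]
\end{lem}

Obtaining local uniformity from convolution powers is an idea of Hochman \cite{Hoc14}. The regularization of trees goes back to Bourgain \cite{Bou10}. Partitions adapted to non-conformal dilations were used for entropy by Rapaport \cite{Rap23}.

\subsection{Organization of the paper}

Section \ref{sec:prelim} contains norm inequalities and the coding of invariant sets. Section \ref{sec:counter} gives non-transverse pairs. Lemma \ref{lem:local} is proved in Section \ref{sec:local}, and Theorem \ref{thm:flat} in Section \ref{sec:flat}. The results on tori are proved in Section \ref{sec:main}.

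\subsection{Notation}

Logarithms are natural. We write $x\lesssim y$ for $x\le Cy$, where $C$ is independent of the scales and phases involved. Cubes and boxes in $G$ refer to a fixed orthonormal eigenbasis, and $g=\dim G$. For $s\in\Omega$ and $t\in\R$, we write $s-t=(s_f-t)_f$. We identify subsets of $\T^d$ with subsets of $[0,1)^d$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Inequalities for $L^q$ norms}

The quantity $\|\mu\|$ is monotone, subadditive and translation invariant. In particular, $\|\kappa*\mu\|\le\kappa(G)\|\mu\|$.

\begin{lem}\label{lem:norm}
Let $Q$ run over the cubes of the unit grid. The following hold with constants depending only on $q$, $g$ and $R$.
\begin{enumerate}
\item[(i)] $\|\mu\|^q$ is comparable to $\sum_Q\mu(Q)^q$. Hence $\mu(x+RB)\lesssim\|\mu\|$, and moving mass by distances at most $R$ changes $\|\mu\|$ by at most a constant factor.
\item[(ii)] Let $t\ge0$ and $\mu=\sum_ic_i\delta_{x_i}*\mu_i$, where $c_i\ge0$ and every $\mu_i$ is supported in $Ra_tB$. Let $\mu_Q$ be the sum of the terms with $x_i\in a_tQ$. Then
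\[
\|\mu\|\lesssim\Big(\sum_Q\|\mu_Q\|^q\Big)^{1/q}\lesssim\Big\|\sum_ic_i\delta_{a_{-t}x_i}\Big\|\max_i\|\mu_i\|.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows by covering balls with boundedly many cubes, and cubes with boundedly many balls of radius $1/2$. For (ii), the function $x\mapsto\mu_Q(x+B)$ is supported in $a_t(Q+(R+1)B)$. These sets have bounded overlap, which gives the first inequality. The second follows from the triangle inequality and (i).
\end{proof}

The measure $\nu_s[0,n)$ has mass comparable to $e^{Hn}$. It is supported in $R_0a_nB$ for a constant $R_0$, which also works in every quotient. Moreover, $\nu_s[t,t+n)=a_t\nu_{s-t}[0,n)$. Thus Lemma \ref{lem:norm} gives
\begin{equation}\label{eq:submult}
\|\nu_s[0,m+n)\|\lesssim\|\nu_{s-m}[0,n)\|\,\|\nu_s[0,m)\|.
\end{equation}
Since $Z$ is locally bounded and bounded below by a positive constant, $\rho$ exists. For each $\eta>0$ we have
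\begin{equation}\label{eq:Z}
Z(n)\le C_\eta e^{(\rho+\eta)n}\qquad(n\ge0).
\end{equation}

The next inequality plays the role of the Kaimanovich--Vershik inequality in \cite{Hoc14}. Its proof uses the substitution $\varphi\mapsto\varphi^{q/2}$, familiar from the Stroock--Varopoulos inequality. Write $\check\kappa$ for the reflection of $\kappa$.

\begin{lem}\label{lem:power}
Let $\kappa$ be a probability measure and $\sigma=(\kappa*\check\kappa)^{*K}$. Then
\[
\|\kappa*\mu\|^{qK}\le\|\sigma*\mu\|\,\|\mu\|^{qK-1}.
\]
\end{lem}

\begin{proof}
Assume $\|\mu\|=1$. Put $\varphi(x)=\mu(x+B)$ and $\psi=\varphi^{q/2}$, so that $\|\psi\|_{L^2}=1$. Jensen's inequality gives $(\kappa*\varphi)^{q/2}\le\kappa*\psi$. By Plancherel's theorem and Jensen's inequality again,
\[
\|\kappa*\mu\|^{qK}\le\Big(\int|\hat\kappa|^2|\hat\psi|^2\Big)^K\le\int|\hat\kappa|^{2K}|\hat\psi|^2=\iint\psi(x)\psi(x-y)\,d\sigma(y)\,dx.
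\]
We have $2u^{q/2}v^{q/2}\le u^{q-1}v+uv^{q-1}$ for $u,v\ge0$, and $\sigma$ is symmetric. The last integral is therefore at most $\int\varphi^{q-1}(\sigma*\varphi)$. By H\"older's inequality, this is at most $\|\sigma*\mu\|$.
\end{proof}

\subsection{Digits of invariant sets}\label{sec:digits}

\begin{dfn}
A factor $(T,D)$ is \emph{separated} if there is $C$ such that, for all $n\ge1$ and all distinct words $u,u'\in D^n$,
\[
\Big|\sum_{l=0}^{n-1}a_{lT}(u_l-u'_l)\Big|\ge e^{-Cn}.
\]
Let $W$ be an invariant subspace containing $D$. The factor is \emph{separated over $W$} if its image in $G/V$ is separated for every invariant subspace $V\not\supset W$.
\end{dfn}

Let $A$ be admissible, and let $X$ be a closed invariant set of entropy $h$. Fix an eigenbasis of $A$, and let $\xi_j$ be the coordinate corresponding to $\chi_j$. By irreducibility, a multiple of $\xi_j$ maps $\Z^d$ injectively into the integers of a number field of degree $d$. Taking norms gives
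\begin{equation}\label{eq:liouville}
|\xi_j(b)|\gtrsim|b|^{-(d-1)}\qquad(b\in\Z^d\setminus\{0\}).
\end{equation}

Let $N$ be even and $P=A^N$. For $x\in[0,1)^d$ and $l\in\Z$, let $x_l\in[0,1)^d$ represent $P^lx$. The \emph{digits} of $x$ are $b_l(x)=Px_l-x_{l+1}\in\Z^d$. They satisfy
\begin{equation}\label{eq:expansion}
P^nx=x_n+\sum_{l=0}^{n-1}P^{n-1-l}b_l(x).
\end{equation}

\begin{lem}\label{lem:digits}
Let $\eps>0$. For every large even $N$, there are finite sets $D,F\subset\Z^d$ such that:
\begin{enumerate}
\item[(i)] all digits of points of $X$ lie in $D+F$;
\item[(ii)] $|D|\le e^{(h+\eps)N}$ and $|F|\le e^{\eps N}$;
\item[(iii)] the map $(u_l)\mapsto\sum_{l<n}P^lu_l$ is injective on $D^n$ for every $n$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $R$ be a large integer depending only on $A$. Put
\[
D=\{R\lfloor b_0(x)/R\rfloor:x\in X\},\qquad F=\{0,\dots,R-1\}^d,
\]
with integer parts taken coordinatewise. This gives (i) and the bound on $|F|$.

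Fix a small $\eta>0$ depending on $A$. Suppose that the $A$-orbits of $x,y\in\T^d$ stay $\eta$-close up to time $N$. Then $x-y=w+u$, where $|A^jw|\le\eta$ for $0\le j\le N$ and $u\in\Z^d$ is bounded. Hence $b_0(x)-b_0(y)=Pu+O(1)$. So $b_0$ takes boundedly many values on each Bowen ball, and the bound on $|D|$ follows.

For (iii), suppose that $\sum_{l=0}^nP^ly_l=0$, with $y_l\in D-D$ and $y_n\ne0$. Each $y_l$ has the form $Pu+w$ with $|u|_\infty\le1$ and $|w|_\infty\le R$. In particular, the stable component of $y_n$ is $O(R)$. From $y_n=-\sum_{j=1}^nP^{-j}y_{n-j}$, its unstable component is $O(1)$ as soon as $e^{N\chi_1}\ge R$. Both constants depend only on $A$. Thus $y_n/R$ is a non-zero integer vector of size $O(1)$ with unstable component $O(1/R)$. For large $R$, this contradicts \eqref{eq:liouville}.
\end{proof}

For $1\le i\le d^+$, let $G_i=\R^i$ with rates $\chi_1/\chi_i,\dots,\chi_i/\chi_i$. Put $\Xi_i=(\xi_1,\dots,\xi_i)$ and $T=N\chi_i$. Then $\Xi_iP=a_T\Xi_i$.

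\begin{lem}\label{lem:separated}
Let $\iota:G_i\to G$ be a linear map commuting with the dilations. Then the factor $(N\chi_i,(\iota\Xi_ib)_{b\in D})$ is separated over $\iota(G_i)$.
\end{lem}

\begin{proof}
By composing $\iota$ with quotient maps, it suffices to prove separation when $\iota\ne0$. The images of the coordinate vectors are orthogonal, because their rates differ. So $|\iota\Xi_ib|\gtrsim|\xi_j(b)|$ for some fixed $j$. By Lemma \ref{lem:digits}(iii), distinct words of length $n$ give a non-zero difference $b\in\Z^d$ of size $e^{O(n)}$. Now apply \eqref{eq:liouville}.
\end{proof}

\subsection{Consequences of Galois independence}

\begin{lem}\label{lem:galois}
Let $A_1,\dots,A_k$ be as in Theorem \ref{thm:main}. Then each $A_c$ is admissible, and:
\begin{enumerate}
\item[(i)] two eigenvalues of different matrices are multiplicatively independent;
\item[(ii)] if $d\ge3$, so are two distinct eigenvalues of the same matrix;
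\item[(iii)] any $d$ of the $dk$ left eigenvectors are linearly independent.
\end{enumerate}
\end{lem}

\begin{proof}
The characteristic polynomials are irreducible, so the eigenvalues are real units different from $\pm1$. A common power of eigenvalues of different matrices is fixed by the Galois group. It is therefore a rational unit, which proves (i).

For (ii), suppose that $\alpha_1^m=\alpha_2^n$. Exchanging $\alpha_2$ and $\alpha_3$ gives $\alpha_2^n=\alpha_3^n$. If $n\ne0$, double transitivity shows that all eigenvalues have the same absolute value, which must be $1$. This is impossible, so $n=m=0$. The absolute values are therefore distinct for $d\ge3$. For $d=2$, this follows from $|\alpha_1\alpha_2|=1$.

For (iii), let $d_1+\dots+d_k=d$. Since each matrix has an eigenbasis, we can successively choose $d_c$ left eigenvectors of $A_c$ so as to obtain a basis. The Galois group acts transitively on the selections of eigenlines with these cardinalities, and it preserves independence.
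\end{proof}

\section{Non-transverse pairs}\label{sec:counter}

Transversality can fail for automorphisms with no common power. A relation between their eigenvalues is enough.

\begin{prop}\label{prop:counter}
Hyperbolic automorphisms $A_1,A_2$ of $\T^2$ with multiplicatively dependent leading eigenvalues are not transverse.
\end{prop}

\begin{proof}
Choose $n_1,n_2\ge1$ such that $A_1^{n_1}$ and $A_2^{n_2}$ both have eigenvalues $\lambda>1$ and $\lambda^{-1}$. Take $0\ne w\in\Q(\lambda)^2$, and let $w=w_c^++w_c^-$ be its unstable and stable decomposition for $A_c$. After multiplying $w$ by an integer, all four vectors $w_c^\pm$ have algebraic integer coordinates. If $v$ is one of them and $\bar v$ is its Galois conjugate, then $\lambda^jv+\lambda^{-j}\bar v\in\Z^2$. Hence $\operatorname{dist}(\lambda^jv,\Z^2)\lesssim\lambda^{-|j|}$ for $j\in\Z$.

For a large integer $L$, the series in
\[
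Y_c=\Big\{\sum_{j\in\Z}\lambda^{jL}(\omega_jw_c^++\omega'_jw_c^-):\ \omega,\omega'\in\{0,1\}^\Z\Big\}
\]
therefore converge uniformly in $\T^2$. The map $A_c^{n_cL}$ acts on $Y_c$ by shifting $\omega$ and $\omega'$ in opposite directions, so its entropy there is at most $\log4$. The set $X_c=\bigcup_{0\le j<n_cL}A_c^jY_c$ is closed and $A_c$-invariant. By Theorem \ref{thm:dim} with $d=2$,
\[
\dim_HX_c\le\frac{2\log4}{L\log\lambda}<1.
\]
However, $X_1\cap X_2$ contains the image of $\{\sum_{j<0}\omega_j\lambda^{jL}w\}$, a Cantor set of positive dimension.
\end{proof}

\section{Proof of the local smoothing lemma}\label{sec:local}

Throughout this section, the system is unsaturated.

\subsection{Smoothing along an invariant line}

For $0\ne u\in G$, let $\lambda_u$ be the uniform probability measure on the segment $[0,1]u$.

\begin{lem}\label{lem:segment}
There is $c_0>0$ such that the following holds for all large $m$. If $u$ is an eigenvector of rate $r$ with $e^{rm}\le|u|\le2e^{rm}$, then
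\[
\|\lambda_u*\nu_s[0,m)\|\le e^{(\rho-c_0)m}\qquad(s\in\Omega).
\]
\end{lem}

\begin{proof}
Let $V=\R u$, let $\pi$ be the projection to $V^\perp$, and write $\nu=\nu_s[0,m)$. We have
\[
(\lambda_u*\nu)(x+B)\le2e^{-rm}(\pi\nu)(\pi x+\pi B).
\]
The left side vanishes unless the $V$-coordinate of $x$ is $O(e^{rm})$. Integration gives
\[
\|\lambda_u*\nu\|\lesssim e^{-rm/q'}Z_V(m),
\]
where $Z_V$ is the function $Z$ for $G/V$.

It remains to bound $Z_V$ uniformly in $V$. There is $C$, independent of $V$, such that $Z_V(m+n)\le CZ_V(m)Z_V(n)$. Enlarging $C$, Lemma \ref{lem:norm}(i) also gives $Z_{V'}(m)\le CZ_V(m)$ for each fixed $m$ and all invariant lines $V'$ sufficiently close to $V$. Such lines have the same rate as $V$.

Put $c_0=(\rho-\rho')/3$, and choose $m_V$ with
\[
C^2Z_V(m_V)\le e^{(\rho'+c_0+r/q')m_V}.
\]
Submultiplicativity gives $Z_{V'}(m)\le C_Ve^{(\rho'+c_0+r/q')m}$ for all $m$ and all $V'$ near $V$. The set of invariant lines is compact, so $C_V$ can be taken uniform. Since $\rho'+c_0=\rho-2c_0$, the lemma follows.
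\end{proof}

\subsection{Arithmetic progressions and random sums}

\begin{proof}[Proof of Lemma \ref{lem:local}]
\emph{Step 1: a progression close to an invariant line.} Let $1/2\le|v|\le e^{2r_+\ell}$, and put $t_0=2r_+\ell/r_-$. Then $|a_{-t}v|\le1$ for $t\ge t_0$.

Consider two non-zero components of $a_{-t}v$ in different eigenspaces. The logarithm of the ratio of their lengths is affine in $t$, with slope bounded away from zero. Hence, for a small constant $c_1>0$ depending only on $G$, there is $t\in[t_0,t_0+\ell]$ at which all these logarithms have absolute value at least $c_1\ell$. The largest component $u$ of $a_{-t}v$ then satisfies
\[
|a_{-t}v-u|\le ge^{-c_1\ell}|u|,\qquad e^{-O(\ell)}\le|u|\le1.
\]
Let $r$ be its rate, and put
\[
m=c_1\ell/r_+,\qquad J=\lceil e^{rm}/|u|\rceil.
\]
Then $J\le e^{C_1\ell}$ for a constant $C_1$. Also $e^{rm}\le|Ju|\le2e^{rm}$ and $J|a_{-t}v-u|\le2g$.

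Let $\upsilon$ be uniform on $\{0,v,\dots,(J-1)v\}$. The measure $a_{-t}\upsilon$ is obtained from $\lambda_{Ju}$ by moving mass a bounded distance. In particular, $\upsilon$ is supported in $Ra_{t+m}B$ for a constant $R$. Let $L$ be any fixed integer with $L\ell\ge t_0+\ell+m$. Apply Lemma \ref{lem:norm}(ii) at the scales $t+m$ and $t$, followed by Lemma \ref{lem:segment} and \eqref{eq:Z}. We obtain
\begin{align}
\|\upsilon*\nu_s[0,L\ell)\|&\lesssim Z(L\ell-t-m)\,\|\lambda_{Ju}*\nu_{s-t}[0,m)\|\,Z(t)\nonumber\\
&\le e^{\rho L\ell-c_0m+o(\ell)},\label{eq:AP}
\end{align}
uniformly in $v$ and $s$.

\emph{Step 2: the random sum.} Put $K'=\lceil e^{2(C_1+1)\ell}\rceil$. The ball of radius $e^{2r_+\ell}$ can be covered by $e^{O(\ell)}$ sets of diameter $1/K'$. Thus there is $K\le e^{O(\ell)}$ such that, among any $2K$ vectors as in the lemma, some $K'$ lie within $1/K'$ of one of them, say $v$. Increase the constant $L$ so that $2Ke^{2r_+\ell}\le e^{r_-L\ell}$. This gives the assertion about the support.

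Let $\beta_0$ be the law of $Yv$, where $Y$ is binomial with parameters $K'$ and $1/2$. Discarding the other summands and using Lemma \ref{lem:norm}(i), we get
\[
\|\beta*\nu_s[0,L\ell)\|\lesssim\|\beta_0*\nu_s[0,L\ell)\|.
\]
The law of $Y$ is unimodal, with largest atom $O(1/\sqrt{K'})$. So $\beta_0-\beta_0*\upsilon$ has total variation $O(J/\sqrt{K'})=O(e^{-\ell})$. Consequently,
\[
\|\beta*\nu_s[0,L\ell)\|\lesssim\|\upsilon*\nu_s[0,L\ell)\|+e^{-\ell}Z(L\ell).
\]
By \eqref{eq:AP} and \eqref{eq:Z}, the lemma holds with $c=\frac12\min\{1,c_0c_1/r_+\}$.
\end{proof}

\section{Proof of the flattening theorem}\label{sec:flat}

Fix $\delta>0$, and take $c,L$ from Lemma \ref{lem:local}. We will choose $\ell$ large in terms of the system and $\delta$, and then let $m$ be large in terms of $\ell$.

\subsection{Extracting a binary tree}

For an integer $j\ge0$, a \emph{box of level $j$} is a cell of the grid whose side, in a direction of rate $r$, is the largest power of $2$ not exceeding $e^{rj\ell}$. These grids are nested. A box of level $j+1$ has at most $2^ge^{\ell\tr G}$ children of level $j$. Put $J=\lceil m/\ell\rceil$.

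Suppose that $S$ is as in Theorem \ref{thm:flat} and $|S|\ge e^{\delta m}$. For $j=0,\dots,J-1$ in turn, divide the occupied boxes of level $j+1$ into those with more than $3^g$ occupied children and the others. Keep a class containing at least half of the remaining points. If it is the first class, call $j$ a \emph{branching level}. Later steps remove only entire boxes of higher levels, so they preserve this property.

The resulting set $S'$ has at least $2^{-J}|S|$ points. It meets boundedly many boxes of level $J$, and has boundedly many points in each box of level $0$. If there are $b$ branching levels, then
\[
2^{-J}e^{\delta m}\le|S'|\lesssim3^{gJ}(2^ge^{\ell\tr G})^b.
\]
Hence $b\ge\delta m/(2\ell\tr G)$ for large $\ell$ and $m$. We can therefore select branching levels $j_1>\dots>j_p$ such that, with $t_i=j_i\ell$ and $t_0=m$,
\begin{equation}\label{eq:levels}
t_i+L\ell\le t_{i-1},\qquad p\ell\ge c_2m,\qquad\text{where }c_2=\frac{\delta}{3L\tr G}.
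\end{equation}

In every occupied box of level $j_i+1$, fix two occupied children whose closures are disjoint. Starting from one occupied box of level $J$, descend by choosing between these two children at the selected levels, and by following a fixed occupied child otherwise. At level $0$, choose a point of $S'$. This produces distinct points $z(\omega)\in S$, for $\omega\in\{0,1\}^p$. We call their set a \emph{tree}.

Put
\[
v_i(\omega_1,\dots,\omega_{i-1})=z(\omega_1,\dots,\omega_{i-1},1,0,\dots,0)-z(\omega_1,\dots,\omega_{i-1},0,0,\dots,0).
\]
Then, for large $\ell$,
\begin{equation}\label{eq:tree}
z(\omega)=z(0)+\sum_{i=1}^p\omega_iv_i(\omega_1,\dots,\omega_{i-1}),\qquad\frac12\le|a_{-t_i}v_i|\le e^{2r_+\ell}.
\end{equation}

\subsection{Smoothing by a tree}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
Let $\kappa$ be the uniform probability measure on a tree. Take $K$ from Lemma \ref{lem:local}, and put $\sigma=(\kappa*\check\kappa)^{*K}$. Using $2K$ independent copies of $\omega$, we realize $\sigma$ as the law of $Y_1+\dots+Y_p$, where $Y_i$ collects the $i$th terms of \eqref{eq:tree} with their signs.

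Let $\mathcal F_i$ be generated by the first $i-1$ bits of all the copies. Conditionally on $\mathcal F_i$, the variable $a_{-t_i}Y_i$ has a law of the kind in Lemma \ref{lem:local}. In particular, \eqref{eq:levels} gives $Y_{i+1}+\dots+Y_p\in2a_{t_i}B$ for large $\ell$.

Let $M_i$ be the maximum, over the atoms of $\mathcal F_i$, of
\[
\|\operatorname{Law}(Y_i+\dots+Y_p\mid\mathcal F_i)*\nu_s[0,t_{i-1})\|,
\]
and put $M_{p+1}=\|\nu_s[0,t_p)\|$. Apply Lemma \ref{lem:norm}(ii) at the scale $t_i$, and then at the scale $t_i+L\ell$. Together with Lemma \ref{lem:local}, this gives
\[
M_i\le C\,Z(t_{i-1}-t_i-L\ell)\,e^{(\rho L-c)\ell}M_{i+1},
\]
with $C$ independent of $\ell$. By \eqref{eq:Z},
\[
M_1\le C_\eta(CC_\eta)^pe^{(\rho+\eta)m-cp\ell}.
\]
Take $\eta=cc_2/4$, and then $\ell$ so large that $CC_\eta\le e^{c\ell/4}$. For large $m$, we conclude that
\[
\|\sigma*\nu_s[0,m)\|=M_1\le e^{(\rho-cc_2/3)m}.
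\]
Now $K$ is fixed. Lemma \ref{lem:power} and \eqref{eq:Z} yield
\[
\|\kappa*\nu_s[0,m)\|\le e^{(\rho-\eps)m},\qquad\eps=\frac{cc_2}{4qK},
\]
for large $m$, uniformly in $s$ and in the tree.

Finally, remove trees from $S$ until fewer than $e^{\delta m}$ points remain. By the triangle inequality, the trees contribute at most $|S|e^{(\rho-\eps)m}$. The remaining points contribute at most $e^{\delta m}Z(m)\le e^{(\rho+2\delta)m}$.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

\subsection{The exponent of a separated system}

We use the following consequence of the Tur\'an--Nazarov inequality \cite{Naz93}. For distinct real numbers $\alpha_1,\dots,\alpha_n$ there is $C$ such that, for every $(c_j)\ne0$ and $0<\eta<1$,
\begin{equation}\label{eq:turan}
\operatorname{Leb}\Big\{y\in[0,1]:\Big|\sum_jc_je^{\alpha_jy}\Big|\le\eta\max_j|c_j|\Big\}\le C\eta^{1/n}.
\end{equation}
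Indeed, that inequality bounds the supremum of the sum on $[0,1]$ by $C\operatorname{Leb}(E)^{1-n}$ times its supremum on any set $E\subset[0,1]$ of positive measure.

\begin{prop}\label{prop:dichotomy}
Let $G\ne0$. If all factors are separated and their periods are pairwise incommensurable, then $\rho\le\max\{H/q,\rho'\}$.
\end{prop}

\begin{proof}
\emph{Step 1: most phases are separated.} Let $R$ be a large constant. Consider the non-zero tuples $y=(y_f)$, where $y_f$ is a difference of two sums $\sum_la_{lT_f}u_l$ over words in $D_f$ of length $\lceil n/T_f\rceil$. There are $O(e^{2Hn})$ such tuples, and each has $\max_f|y_f|\ge e^{-O(n)}$. Let $E_n\subset\Omega$ be the image of the compact set of $s\in\prod_f[0,T_f]$ for which
\[
\Big|\sum_fa_{s_f}y_f\Big|\le e^{-r_-Rn}
\]
for some such tuple. Put $m=Rn$. If $s-m\notin E_n$, then $\nu_s[m,m+n)$ is the counting measure on a $1$-separated set.

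Let $\Omega_0\subset\Omega$ be the closure of the orbit of $0$ under the flow $s\mapsto s-t$. This subtorus projects onto every pair of coordinates. Its Lie algebra therefore contains a vector $w$ with distinct coordinates.

For each tuple $y$, choose a coordinate of $G$ in which some $y_f$ has size at least $e^{-O(n)}$. Along $s+\tau w$, this coordinate of $\sum_fa_{s_f}y_f$ is an exponential sum in $\tau$ with distinct exponents. The segment $0\le\tau\le1$ crosses boundedly many fundamental domains. Thus \eqref{eq:turan}, summed over the tuples, shows that for a suitable $R$ and all large $n$,
\[
\operatorname{Leb}\{\tau\in[0,1]:s+\tau w\in E_n\}\le1/4\qquad(s\in\Omega).
\]
Every flow-invariant probability measure is $\Omega_0$-invariant, so it gives $E_n$ mass at most $1/4$. Since $E_n$ is closed, weak compactness shows that every sufficiently long orbit segment spends at most half of its time in $E_n$.

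\emph{Step 2: a gain at separated phases.} Suppose that $\rho>\max\{H/q,\rho'\}$. Choose $\delta>0$ with $2\delta R<\rho-H/q$. If $s-m\notin E_n$, let $S_Q$ be the set of atoms of $\nu_s[m,m+n)$ in $a_mQ$. Then
\[
\Big(\sum_Q|S_Q|^q\Big)^{1/q}\lesssim Z(n),
\]
and $O(e^{Hn})$ of these sets are non-empty. Lemma \ref{lem:norm}(ii) and Theorem \ref{thm:flat} give
\[
\|\nu_s[0,m+n)\|\lesssim e^{(\rho-\eps)m}Z(n)+e^{(\rho+2\delta)m+Hn/q}.
\]
With $n'=m+n$, the left side is therefore at most $e^{(\rho-c')n'}$, for a constant $c'>0$ and all large $n$.

\emph{Step 3: iteration.} Fix $n$ so large that also $Z(n')\le e^{(\rho+c'/8)n'}$, and the constant in \eqref{eq:submult} is at most $e^{c'n'/8}$. Let $J$ be large and $s\in\Omega$. By Step 1 and averaging, there is $t\in[0,n')$ such that $s-t-jn'-m\notin E_n$ for at least half of the integers $0\le j<J$. Splitting at the points $t+jn'$ gives
\[
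\|\nu_s[0,(J+1)n')\|\le C_ne^{(\rho-c'/4)Jn'}.
\]
This holds for every $s$, contradicting the definition of $\rho$.
\end{proof}

\begin{thm}\label{thm:count}
Suppose that the periods are pairwise incommensurable. In each of the following cases,
\[
\sup_{s,x}\nu_s[0,n)(x+B)\le e^{(\Gamma+o(1))n}.
\]
\begin{enumerate}
\item[(a)] Each factor $f$ is separated over an invariant subspace $W_f$, and
\[
\Gamma=\max_I\Big(\sum_{f\in I}h_f-\tr\sum_{f\in I}W_f\Big),
\]
where $I$ runs over all sets of factors, including the empty set.
\item[(b)] All rates equal $1$, and $D_f=\iota_f(D_{f,1}\times\dots\times D_{f,k_f})$ for a linear map $\iota_f:\R^{k_f}\to G$. Each $(T_f,D_{f,j})$ is a separated factor on $\R$ with $\log|D_{f,j}|\le\theta_fT_f$, and
\[
\Gamma=\max_{V\subset G}\Big(\sum_f\theta_f\dim\iota_f^{-1}(V)-\dim V\Big).
\]
\end{enumerate}
\end{thm}

\begin{proof}
Put $H_*=H$ in case (a), and $H_*=\sum_fk_f\theta_f\ge H$ in case (b). By Lemma \ref{lem:norm}(i), it suffices to prove
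\begin{equation}\label{eq:induction}
\rho\le H_*/q+\Gamma/q'
\end{equation}
and let $q\to\infty$. Note that $\Gamma\ge0$.

(a) We use induction on $\dim G$. Removing a factor with $W_f=0$ decreases each of $\rho$, $H_*$ and $\Gamma$ by $h_f$. So we may assume that there are no such factors. If $G=0$, no factor remains and $\rho=0$. Otherwise all factors are separated.

The system on $G/V$ satisfies the hypothesis with the subspaces $(W_f+V)/V$. Since $\tr((W+V)/V)+\tr V\ge\tr W$, its constant satisfies $\Gamma(G/V)-\tr V\le\Gamma$. By induction, $\rho'\le H_*/q+\Gamma/q'$. Proposition \ref{prop:dichotomy} gives \eqref{eq:induction}.

(b) We use induction on $\dim G+\sum_fk_f$. If some $\iota_f$ is not injective, the image of one coordinate vector lies in the span of the images of the others. Remove that coordinate. By the triangle inequality, $\rho$ decreases by at most $\theta_f$. The rank of $\iota_f$ modulo any $V$ is unchanged, so $H_*$ and $\Gamma$ both decrease by exactly $\theta_f$. Induction applies.

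If all $\iota_f$ are injective, then all factors are separated. The case $G=0$ is again trivial. Otherwise $\Gamma(G/V)-1\le\Gamma$ for every line $V$, and we conclude as in (a).
\end{proof}

\subsection{The dimension of invariant sets}

We use the notation of Section \ref{sec:digits}. In the remaining sections, constants in $O(\eps)$ depend only on the matrices. Other constants may also depend on $\eps$, $N$ and the digit sets.

\begin{lem}\label{lem:slice}
Let $1\le i\le d^+$. The number of words $(b_l)\in(D+F)^n$ for which $\Xi_i(\sum_{l<n}P^{n-1-l}b_l)$ lies in a prescribed ball of bounded radius is
\[
\lesssim\exp\big(nN((h-S_i)^++3\eps)\big).
\]
\end{lem}

\begin{proof}
Write each digit as a sum of an element of $D$ and an element of $F$. Fix the latter in one of at most $e^{\eps nN}$ ways. Apply Theorem \ref{thm:count}(a) to the single factor of Lemma \ref{lem:separated} on $G_i$, over the interval $[0,nN\chi_i)$. Here $\Gamma\le(h+\eps-S_i)^+/\chi_i$.
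\end{proof}

The \emph{critical index} of $(A,X)$ is the least $i\ge1$ with $S_i\ge h$. It exists because $S_{d^+}$ is the entropy of $A$ on $\T^d$. For this $i$,
\begin{equation}\label{eq:critical}
\Delta_A(h)=i-1+\theta,\qquad\theta=\frac{h-S_{i-1}}{\chi_i}\in[0,1].
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:dim}]
Choose $N$ so that Lemma \ref{lem:digits} applies to both $A$ and $A^{-1}$. The $l$th digit of $x$ for $A^{-1}$ is $-P^{-1}b_{-l-1}(x)$. Put $n_j=\lfloor n/(N\chi_j)\rfloor$ and $n_{d^++1}=0$.

\emph{Upper bound.} Let $i$ be critical. There are at most $e^{(h+2\eps)n/\chi_i}$ choices of the first $n_i$ digits. By \eqref{eq:expansion}, each determines $\xi_j(x)$ up to $O(e^{-n\chi_j/\chi_i})$. Hence the unstable projection of $X$ is covered by
\[
\lesssim\exp\Big(\frac{(h+2\eps)n}{\chi_i}+n\sum_{j<i}\Big(1-\frac{\chi_j}{\chi_i}\Big)\Big)=e^{(\Delta_A(h)+O(\eps))n}
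\]
balls of radius $e^{-n}$. The same argument for $A^{-1}$ covers the stable projection. Multiplying the two bounds gives the upper bound for $\overline{\dim}_BX$.

\emph{Lower bound.} Let $U$ be a ball of radius $e^{-n}$. For $x\in U$, the vector $\Xi_j(P^{n_j}x)$ varies by $O(1)$. Once the first $n_{j+1}$ digits of $x\in X\cap U$ are fixed, \eqref{eq:expansion} shows that Lemma \ref{lem:slice}, with index $j$, applies to the next $n_j-n_{j+1}$ digits. Summation by parts gives
\[
\sum_{j=1}^{d^+}\Big(\frac1{\chi_j}-\frac1{\chi_{j+1}}\Big)(h-S_j)^+=\frac h{\chi_1}-\Delta_A(h),
\]
where $1/\chi_{d^++1}=0$. Thus the first $n_1$ digits take
\[
\lesssim\exp\big(hNn_1-\Delta_A(h)n+O(\eps)n\big)
\]
values on $X\cap U$. The analogous bound holds for the first $n_1^-$ digits for $A^{-1}$, where $n_1^-$ is defined from the exponents of $A^{-1}$.

Choose a $P$-ergodic measure $\mu$ on $X$ of entropy at least $N(h-\eps)$. The finite partition given by $b_0$ is a two-sided generator. Indeed, if $x,y$ have the same digits, then $P^l(x-y)=x_l-y_l$ is bounded for $l\in\Z$, so $x=y$.

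Apply the Shannon--McMillan--Breiman theorem along the increasing intervals $[-n_1^-,n_1)$, for integers $n$. These form a tempered F\o lner sequence, so the theorem holds almost everywhere \cite{Lin01}. We obtain a set $X'$ of positive measure such that, for all large $n$, every corresponding cylinder meeting $X'$ has measure at most $e^{-N(h-2\eps)(n_1+n_1^-)}$. Therefore
\[
\mu(X'\cap U)\lesssim\exp\big(-(\Delta_A(h)+\Delta_{A^{-1}}(h)-O(\eps))n\big).
\]
The mass distribution principle completes the proof.
\end{proof}

\subsection{Intersections}

Let the matrices and sets be as in Theorem \ref{thm:main}. Let $E$ be the quotient of $(\R^d)^k$ by the diagonal, and let $\Lambda$ be the quotient map. Put
\[
\gamma=\Big(\sum_c\dim_HX_c-\dim E\Big)^+,\qquad\dim E=d(k-1).
\]
Let $M(n)$ be the least number such that, for every $z\in E$, the set
\[
\Sigma(z,n)=\{x\in X_1\times\dots\times X_k:|\Lambda x-z|\le e^{-n}\}
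\]
can be covered by $M(n)$ balls of radius $e^{-n}$.

\begin{prop}\label{prop:thick}
We have $M(n)\le e^{(\gamma+o(1))n}$.
\end{prop}

\begin{proof}
Index the $2k$ maps $A_c^{\pm1}$ by $f=(c,\pm)$. Write $\chi_{f,j}$ for their positive exponents, $v_{f,j}$ for the eigenvectors placed in the $c$th copy of $\R^d$, and $\xi_{f,j}$ for the dual coordinates. The $v_{f,j}$ form a basis of $(\R^d)^k$. Let $i_f$ and $\theta_f$ be given by \eqref{eq:critical}, and put $p=\sum_f(i_f-1)$. By Theorem \ref{thm:dim},
\begin{equation}\label{eq:sumdim}
\sum_c\dim_HX_c=p+\sum_f\theta_f.
\end{equation}

Fix $\eta>0$ such that $1+\eta\le\chi_{f,j+1}/\chi_{f,j}$ whenever this ratio is defined. Given $\eps>0$, choose $N$ so that Lemma \ref{lem:digits} gives sets $D^f,F^f$ for all $f$. Put $m=\eta n$, and let $U$ be a ball of radius $e^{-n}$. We claim that $U\cap\Sigma(z,n+m)$ can be covered by
\begin{equation}\label{eq:claim}
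\lesssim e^{(\gamma+O(\eps))m}
\end{equation}
balls of radius $e^{-n-m}$. This gives $M((1+\eta)n)\lesssim e^{(\gamma+O(\eps))\eta n}M(n)$. Iterating $O(\log n)$ times and then letting $\eps\to0$ proves the proposition.

\emph{Step 1: fixing the coarse digits.} Put
\[
T_f=N\chi_{f,i_f},\qquad r_{f,j}=\frac{\chi_{f,j}}{\chi_{f,i_f}},\qquad n_f=\Big\lfloor\frac n{T_f}\Big\rfloor,\qquad n'_f=\Big\lfloor\frac{n+m}{T_f}\Big\rfloor.
\]
By Lemma \ref{lem:slice} at the critical index, the first $n_f$ digits for the map $f$ take $\lesssim e^{O(\eps)n}$ values on the points under consideration. Fix them for every $f$. For $n_f\le l<n'_f$, write the $l$th digit as $u_{f,l}+u'_{f,l}$, with $u_{f,l}\in D^f$ and $u'_{f,l}\in F^f$. Fix all $u'_{f,l}$ as well. The total number of choices so far is $\lesssim e^{O(\eps)m}$.

Below, ``const'' denotes quantities depending only on these choices and on $U,z,n$. If $j>i_f$, then \eqref{eq:expansion} gives
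\begin{equation}\label{eq:fast}
\xi_{f,j}(x)=\mathrm{const}+O(e^{-nr_{f,j}})=\mathrm{const}+O(e^{-n-m}).
\end{equation}
For $j\le i_f$, it gives
\begin{equation}\label{eq:slow}
e^{(n+m)r_{f,j}}\xi_{f,j}(x)=\mathrm{const}+\sum_{n_f\le l<n'_f}e^{r_{f,j}t_{f,l}}\xi_{f,j}(u_{f,l})+O(1),
\end{equation}
where $t_{f,l}=n+m-(l+1)T_f$. These times are exactly the points of $(n+m+T_f\Z)\cap[0,m)$.

\emph{Step 2: the associated system.} Let $E_0$ be spanned by the $\Lambda v_{f,j}$ with $j<i_f$, and let $\bar v_f$ be the image of $\Lambda v_{f,i_f}$ in $E/E_0$. Define
\[
G=\Big(\bigoplus_f\R^{i_f-1}\Big)\oplus E/E_0,
\]
with rate $r_{f,j}$ on the $j$th coordinate of the summand $f$, and rate $1$ on $E/E_0$. The factor $f$ has period $T_f$ and digits
\[
\big(\xi_{f,1}(u),\dots,\xi_{f,i_f-1}(u)\big)\oplus\xi_{f,i_f}(u)\bar v_f\qquad(u\in D^f).
\]
By Lemma \ref{lem:separated}, it is separated over $W_f=\R^{i_f-1}\oplus\R\bar v_f$.

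For $j<i_f$, the left side of \eqref{eq:slow} varies by $O(1)$ on $U$, because $(n+m)r_{f,j}\le n$. Next, reduce the relation $\Lambda x=z+O(e^{-n-m})$ modulo $E_0$ and use \eqref{eq:fast}. This gives
\[
\sum_fe^{n+m}\xi_{f,i_f}(x)\bar v_f=\mathrm{const}+O(1).
\]
Together with \eqref{eq:slow}, these constraints show that the number of possible families $(u_{f,l})$ is at most the $\nu_s[0,m)$-mass of a ball of bounded radius, where $s_f=n+m$.

Once the $u_{f,l}$ are fixed, all coordinates with $j\ge i_f$ are determined up to $O(e^{-n-m})$. The remaining $p$ coordinates vary by $O(e^{-n})$. They satisfy a linear system of rank $\dim E_0$, up to an error $O(e^{-n-m})$. So $O(e^{(p-\dim E_0)m})$ balls suffice for each family. To prove \eqref{eq:claim}, it remains to show that Theorem \ref{thm:count} applies with
\begin{equation}\label{eq:goal}
p-\dim E_0+\Gamma\le\gamma+O(\eps).
\end{equation}

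\emph{Step 3: the case $d\ge3$.} By Lemma \ref{lem:galois}(i) and (ii), the periods are pairwise incommensurable. We have $h_f\le\sum_{j<i_f}r_{f,j}+\theta_f+O(\eps)$. Hence Theorem \ref{thm:count}(a) applies with
\[
\Gamma\le\max_I\Big(\sum_{f\in I}\theta_f-\rank(\bar v_f)_{f\in I}\Big)+O(\eps).
\]
Any $\dim E$ of the vectors $\Lambda v_{f,j}$ are independent. Otherwise, a non-zero diagonal vector would be annihilated by the $d$ omitted coordinates, contrary to Lemma \ref{lem:galois}(iii). Thus
\[
\dim E_0=\min\{p,\dim E\},\qquad\rank(\bar v_f)_{f\in I}=\min\{|I|,\dim E-\dim E_0\}.
\]
Since $0\le\theta_f\le1$, the maximum over $I$ equals $(\sum_f\theta_f-\dim E+\dim E_0)^+$. Considering separately $p\le\dim E$ and $p>\dim E$, we obtain \eqref{eq:goal} from \eqref{eq:sumdim}.

\emph{Step 4: the case $d=2$.} Here $p=0$, $E_0=0$ and $G=E$. The factors $(c,+)$ and $(c,-)$ have the same period, the same phase and the same value $\theta_c$. Merge them into one factor. By Lemma \ref{lem:galois}(i), the $k$ resulting periods are pairwise incommensurable, so Theorem \ref{thm:count}(b) applies with $\theta_c+O(\eps)$.

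For a subspace $V\subset E$, let $U_c$ be the subspace of the $c$th copy of $\R^2$ that $\Lambda$ maps into $V$. Put $m_c=\dim U_c$ and $m_*=\min_cm_c$. Since $V\supset\Lambda(\bigoplus_cU_c)$,
\[
\dim V\ge\sum_cm_c-\dim\bigcap_cU_c\ge\sum_cm_c-m_*.
\]
Therefore
\[
\sum_c\theta_cm_c-\dim V\le m_*\Big(1-\sum_c(1-\theta_c)\Big)\le2\Big(\sum_c\theta_c-(k-1)\Big)^+=\gamma.
\]
This proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $y\in\bigcap_c(X_c+z_c)$, and let $x^c\in[0,1)^d$ represent $y-z_c$. The tuple $(x^c)_c$ lies in one of finitely many fibres of $\Lambda$, and $y=x^1+z_1$ in $\T^d$. Proposition \ref{prop:thick} gives the required bound.
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:plane}]
The unit group of a real quadratic field has rank one. So multiplicatively independent leading eigenvalues generate distinct quadratic fields, and the matrices are Galois independent. Theorem \ref{thm:main} gives transversality. The converse is Proposition \ref{prop:counter}.
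\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:orbits}]
(i) The upper bound follows from $\dim_HX_c=\dim_BX_c$. For the lower bound, take Frostman measures $\mu_c$ on $X_c$ with exponents at least $\dim_HX_c-\eps$. Proposition \ref{prop:thick}, applied to $X_1$ and $-X_2$, shows that every ball of radius $e^{-n}$ has $\mu_1*\mu_2$-mass at most
\[
\exp\big(-(\dim_HX_1+\dim_HX_2-\gamma-2\eps-o(1))n\big).
\]
Since $\dim_HX_1+\dim_HX_2-\gamma=\min\{d,\dim_HX_1+\dim_HX_2\}$, the mass distribution principle applies.

(ii) For each $c$, consider the countable family of closed invariant sets $\bigcap_{n\in\Z}A_c^nU$, where $U$ is a finite union of closed dyadic cubes. Every closed invariant set is a decreasing intersection of members of this family. Their entropies converge to its entropy, by the variational principle and upper semicontinuity of entropy for expansive maps. By Theorem \ref{thm:dim}, their dimensions converge too.

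Hence every exceptional point lies in $Y_1\cap Y_2$ for members $Y_1,Y_2$ of the two families with $\dim_HY_1+\dim_HY_2<d$. By Theorem \ref{thm:main}, each of these countably many intersections has upper box dimension zero.
\end{proof}

\end{document}
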